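# Prime orders of abelian varieties and of Jacobians of genus 2 and 3

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $g\ge2$ we prove an unconditional asymptotic formula for the probability that a principally polarized abelian variety of dimension $g$ over $\mathbb F_q$ has a prime number of points. The same formula holds for Jacobians of curves of genus 2 and 3. In genus 2 this proves the conjecture of Castryck, Folsom, Hubrechts and Sutherland. We also prove the genus 3 case, over prime fields, of a conjecture of Ballini, Lombardo and Verzobio, and show that almost every ordinary isogeny class of abelian threefolds contains a Jacobian.

## 1. Introduction

Let $q$ be a power of a prime $p$. We choose curves and principally polarized abelian varieties (ppav's) over $\mathbb F_q$ with probability proportional to $1/|\mathrm{Aut}|$.

### Previous results

Galbraith and McKee [GM] conjectured a formula for the probability that an elliptic curve over $\mathbb F_p$ has prime order. David, Koukoulopoulos and Smith [DKS] reduced it to an unproved statement about primes in very short intervals. Castryck, Folsom, Hubrechts and Sutherland [CFHS] conjectured the analogue for Jacobians of genus 2. To my knowledge, the best results towards their conjecture are the lower bounds coming from Adleman–Huang [AH] and Lenstra–Pila–Pomerance [LPP], which lose powers of $\log p$.

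Gekeler [Ge] expressed the size of an isogeny class of elliptic curves as a product of local densities. Achter, Altuğ, Garcia and Gordon [AAGG] and Ma and Yap [MY] extended this to higher dimension. Ma and Yap determined the distribution of the *trace* of Frobenius on ppav's over $\mathbb F_p$, with $L^1$ error $(\log p)^{-1+\varepsilon}$. This proved the conjecture of Ballini, Lombardo and Verzobio [BLV] for ppav's and for curves of genus 2. In genus 3 they obtained it only after symmetrizing under $t\mapsto -t$, because a general threefold is a Jacobian only up to quadratic twist.

### New results

For a prime $\ell\ne p$, let $G_\ell$ be the set of elements of $\mathrm{GSp}_{2g}(\mathbb Z_\ell)$ with multiplier $q$. Let $G_p=\mathrm{GL}_g(\mathbb Z_p)$. Give each its invariant probability measure. Let $\delta_\ell$ be the probability that $\ell\nmid\det(1-\gamma)$ for $\gamma\in G_\ell$, and put
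$$\mathfrak S_g(q)=\prod_\ell\frac{\delta_\ell}{1-1/\ell}.$$
The values of $\delta_\ell$ are known (see [CFHS]):
$$\delta_\ell=\sum_{r=0}^g\ell^r\prod_{j=1}^r\frac1{1-\ell^{2j}}\quad(\ell\mid q-1),\qquad \delta_\ell=\sum_{r=0}^g\prod_{j=1}^r\frac1{1-\ell^j}\quad(\ell\nmid q-1).$$

**Theorem 1.** Fix $g\ge2$ and $B>0$. For all prime powers $q$ we have $\mathfrak S_g(q)\asymp_g1$, and a random $g$-dimensional ppav $A/\mathbb F_q$ satisfies
$$\Pr\big(|A(\mathbb F_q)|\text{ is prime}\big)=\frac{\mathfrak S_g(q)}{g\log q}+O_{g,B}\big((\log q)^{-B}\big).$$
For $g=2$ and $g=3$, the same formula holds for the Jacobian of a random curve of genus $g$.

**Corollary 2.** The following conjectures of [CFHS], numbered as in the arXiv version, are true.

* **Conjectures 2 and 7.** The probability that a genus 2 Jacobian over $\mathbb F_q$ has prime order, divided by the density of primes in the Hasse–Weil interval, is $\mathfrak S_2(q)+o(1)$.
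* **Conjecture 3.** For curves $y^2=f(x)$ over $\mathbb F_p$ with $f$ a monic squarefree quintic, this ratio is $\frac9{19}\mathfrak S_2(p)+o(1)$.
* **Conjecture 5.** A genus 2 Jacobian over $\mathbb F_p$ has cyclic group of points with probability $\prod_{\ell\neq p}\Pr_{\gamma\in G_\ell}\big(\dim\ker(\gamma-1\bmod\ell)\le1\big)+o(1)$.

Let $f_A$ denote the characteristic polynomial of Frobenius.

**Theorem 3.** There is an absolute $\delta>0$ such that, for a random genus 3 curve $C$ and a random three-dimensional ppav $A$ over $\mathbb F_q$,
$$\sum_f\big|\Pr(f_{\mathrm{Jac}\,C}=f)-\Pr(f_A=f)\big|\ll q^{-\delta}.$$

**Corollary 4.** (a) The Ballini–Lombardo–Verzobio conjecture, in the form [MY, Conjecture 1.4], holds for curves of genus 3.

(b) For some $\delta'>0$, all but $O(q^{3-\delta'})$ of the $\asymp q^3$ isogeny classes of ordinary abelian threefolds over $\mathbb F_q$ contain the Jacobian of a smooth curve.

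The implied constant in Theorem 1 is ineffective. We make no claim for elliptic curves or for curves of genus at least 4.

### Method

We start from the idea of Martin, Pollack and Smith [MPS]. They average a non-multiplicative Euler product by truncating it and sorting its arguments into configurations of local data. The weights of the configurations sum to exactly 1, because they are probabilities in a matrix group.

Here that identity replaces upper bounds for singular local densities. Keeping only the small configurations gives a *lower* bound for the distribution of $f_A$. This lower bound has mass almost 1, so it is an $L^1$ approximation (Theorem 5.2). Its periods are small enough that it can be summed over prime values of $f_A(1)$.

Theorem 3 needs a separate argument. It is a second moment estimate along Hecke correspondences, modelled on the Daboussi–Kátai–Bourgain–Sarnak–Ziegler criterion [BSZ].

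## 2. Notation and quoted results

Fix $g\ge2$ and put $d=g(g+1)/2$. The constants $c,C>0$ depend only on $g$ and may change from line to line. We assume $q$ is large. The symbol $\mathbb E$ denotes the Haar mean on $\widehat{\mathbb Z}^g$ or $\mathbb Z_\ell^g$.

For $b=(b_1,\dots,b_g)$ put
$$h_b(x)=x^g+b_1x^{g-1}+\dots+b_g=\prod_i(x-\beta_i),\qquad f_b(T)=T^gh_b(T+q/T),$$
$$J(b)=\prod_i(\beta_i^2-4q),\qquad D(b)=J(b)\operatorname{disc}h_b,\qquad N(b)=h_b(q+1).$$
Let $\mathcal R$ be the set of real $b$ with all $\beta_i\in[-2\sqrt q,2\sqrt q]$. Every ppav has $f_A=f_b$ for a unique $b\in\mathcal R\cap\mathbb Z^g$, and then $|A(\mathbb F_q)|=N(b)$. Write $P(b)=\Pr(f_A=f_b)$.

Set $\nu_\infty(b)=(2\pi)^{-g}q^{-d}|D(b)|^{1/2}\mathbf 1_{\mathcal R}(b)$. Weyl's integration formula for $\mathrm{USp}_{2g}$ gives $\int\nu_\infty=1$. In the variables $b_i/q^{i/2}$, the function $q^{d/2}\nu_\infty$ is independent of $q$ and compactly supported. It is Hölder continuous of exponent $1/2$, since $D$ vanishes on $\partial\mathcal R$. Riemann sums therefore give, for $\varphi$ of period $m\le\sqrt q$,
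$$\sum_{b\in\mathbb Z^g}\nu_\infty(b)\varphi(b)=\mathbb E\varphi+O\big(m^{1/2}q^{-1/4}\,\mathbb E|\varphi|\big).\tag{2.1}$$

Besides classical facts, we use the following results.

**(I1)** (Deligne [D1], Howe [Ho].) Let $b\in\mathcal R\cap\mathbb Z^g$ with $f_b$ irreducible and $p\nmid b_g$. Let $K=\mathbb Q(\varpi)$, where $f_b(\varpi)=0$. There is a totally imaginary $\iota\in K^\times$ such that the groupoid of ppav's with $f_A=f_b$ is equivalent to that of the following pairs $(M,\psi)$. The module $M$ is a $\mathbb Z[\varpi,\bar\varpi]$-lattice in a one-dimensional $K$-space. The form $\psi$ is perfect and alternating on $M$, satisfies $\psi(rx,y)=\psi(x,\bar ry)$, and has $\psi(x,\iota x)>0$ for $x\ne0$.

**(I2)** (Thorner–Zaman [TZ, Theorem 1.2].) Let $F$ be a number field of degree $g$. The $L$-functions of the quadratic Hecke characters of $F$ with analytic conductor at most $Q$ have in total $O_g((QT^g)^{10^7(1-\sigma)})$ zeros with $\Re s>\sigma$ and $|\Im s|\le T$.

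**(I3)** (Matomäki–Shao–Tao–Teräväinen [MSTT, Theorem 1.1(ii)], extending work of Zhan.) Put $\Lambda_m(n)=\frac m{\phi(m)}\mathbf 1_{(n,m)=1}$. Let $\Lambda^\sharp=\Lambda_m$ for $m$ the product of the primes below $\exp((\log X)^{1/10})$. If $X^{5/8+\varepsilon}\le H\le X^{1-\varepsilon}$, then
$$\sup_\alpha\Big|\sum_{X<n\le X+H}(\Lambda(n)-\Lambda^\sharp(n))e(\alpha n)\Big|\ll_{B,\varepsilon}H(\log X)^{-B}.$$

**(I4)** (Chai [Ch].) For $\ell\ne p$, the $\ell$-power Hecke orbit of an ordinary point is Zariski dense in $\mathcal A_g\otimes\overline{\mathbb F}_p$.

**(I5)** (Deligne [D2], with Katz's bounds for Betti numbers [Ka].) Say that a variety $Y/\mathbb F_q$ has *complexity at most* $\Delta\geq2$ if, over $\overline{\mathbb F}_q$, it is a difference of two closed subsets of $\mathbb P^k$ defined by forms of degree at most $\Delta$. The integer $k$ will always be bounded. If $\dim Y=e$, then $|Y(\mathbb F_q)|\ll\Delta^{O(1)}q^e$. If $Y$ is geometrically irreducible, then $|Y(\mathbb F_q)|=q^e+O(\Delta^{O(1)}q^{e-1/2})$.

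**Level structures.** Fix $n\ge3$ prime to $p$. Let $E$ run over the isomorphism classes of Galois modules $(\mathbb Z/n)^{2g}$ over $\mathbb F_q$ with a perfect alternating pairing into $\mu_n$. These correspond to the $\mathrm{Sp}_{2g}(\mathbb Z/n)$-conjugacy classes of similitudes with multiplier $q$, and $1/|\mathrm{Aut}\,E|$ is the density of the class.

Let $X_E$ be the fine moduli space of ppav's with a symplectic isomorphism $E\cong A[n]$. Counting such isomorphisms gives
$$\sum_A\frac{\varphi(A)}{|\mathrm{Aut}\,A|}=\sum_E\frac1{|\mathrm{Aut}\,E|}\sum_{x\in X_E(\mathbb F_q)}\varphi(A_x).\tag{2.2}$$
Geometrically, $X_E$ is a fibre of the smooth quasi-projective scheme $\mathcal A_{g,n}/\mathbb Z[1/n,\zeta_n]$, and it is irreducible [FC]. Hence $|X_E(\mathbb F_q)|=q^d+O_n(q^{d-1/2})$. Taking $n\in\{3,4\}$, we get
$$\sum_A1/|\mathrm{Aut}\,A|=q^d\big(1+O(q^{-1/2})\big).\tag{2.3}$$

## 3. Local densities and configurations

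Map $G_\ell$ to $\mathbb Z_\ell^g$ as follows. For $\ell\ne p$, send $\gamma$ to the $b$ for which $f_b$ is its characteristic polynomial. For $\ell=p$, send $\gamma$ to the $b$ for which $h_b$ is the characteristic polynomial of $\gamma+q\gamma^{-1}$. Let $\mu_\ell$ be the image measure. In both cases $\delta_\ell=\mu_\ell(\ell\nmid N)$.

Call $b\in\mathbb Z_\ell^g$ *admissible* if $D(b)\ne0$ and, when $\ell=p$, also $p\nmid b_g$. Put
$$O=\mathbb Z_\ell[\beta]=\mathbb Z_\ell[x]/(h_b),\qquad R=O[\varpi]=O[T]/(T^2-\beta T+q),\qquad\bar\varpi=\beta-\varpi.$$
For admissible $b$, the algebras $F_\ell=O\otimes\mathbb Q$ and $K_\ell=R\otimes\mathbb Q$ are étale. Let $U$ be the $g$-dimensional torus $\{x\in K_\ell:x\bar x=1\}$.

On every torus we use the measure $|\omega|$, where $\omega=\bigwedge dt_i/t_i$ for a basis $(t_i)$ of the character group. Explicitly, write $\omega=a\omega_0$ with $\omega_0$ defined over the ground field, and put $|\omega|=|a||\omega_0|$.

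A *symplectic module* is an $R$-lattice $M$ in a free $K_\ell$-module of rank one, with a perfect alternating $\mathbb Z_\ell$-valued form $\psi$ satisfying $\psi(rx,y)=\psi(x,\bar ry)$. There are finitely many up to isomorphism. Their automorphism groups are compact open subgroups of $U(\mathbb Q_\ell)$. Define
$$m_\ell(b)=\sum_{(M,\psi)}\frac1{\operatorname{vol}\mathrm{Aut}(M,\psi)},\qquad\nu_\ell(b)=|D(b)|_\ell^{1/2}m_\ell(b).$$
Set $\nu_\ell(b)=0$ for inadmissible $b$.

For a maximal ideal $\mathfrak m$ of $O$, let $1+\chi(\mathfrak m)$ be the number of distinct roots of $T^2-\beta T+q$ in $O/\mathfrak m$. Put
$$\rho_\ell(b)=\prod_{\mathfrak m}\Big(1-\frac{\chi(\mathfrak m)}{|O/\mathfrak m|}\Big)^{-1},$$
except that $\rho_p(b)=0$ when $p\mid b_g$. This depends only on $b\bmod\ell$.

**Lemma 3.1.** Uniformly in $\ell$ and $q$:

(a) $\mu_\ell(\ell^j\mid D)\ll\ell^{-cj}$.

(b) $\nu_\ell$ is the density of $\mu_\ell$. In particular, $\mathbb E\nu_\ell=1$.

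(c) If $v_\ell(D(b))=j$, then $\nu_\ell$ is constant on $b+\ell^{3j+1}\mathbb Z_\ell^g$.

(d) If $D(b)\ne0$, then $\nu_\ell(b)\ge\rho_\ell(b)$, with equality when $\ell\nmid D(b)$.

(e) $\kappa_\ell:=\mathbb E\rho_\ell$ satisfies $1\ll\kappa_\ell\le1$ and $\kappa_\ell=1-O(\ell^{-2})$.

*Proof.* (a) Consider a polynomial over $\mathbb Z_\ell$ with nonzero reduction, of bounded degree in boundedly many variables. It is divisible by $\ell^j$ on a set of measure $O(\ell^{-cj})$. In one variable this follows by factoring over $\overline{\mathbb Q}_\ell$. The general case follows by induction, applied to a coefficient with nonzero reduction.

For $\ell=p$, apply this to the discriminant of the characteristic polynomial of $\gamma$. It has the same absolute value as $D$, and $\mathrm{GL}_g(\mathbb Z_p)$ has measure $\gg1$ among all integral matrices.

For $\ell\ne p$, let $\Phi:\mathbb A^k\to\mathrm{Sp}_{2g}$ be a fixed product of root subgroups over $\mathbb Z$ that is surjective over every field. For each $\gamma\in G_\ell$, the polynomial $t\mapsto D(\gamma\Phi(t))$ has nonzero reduction. Apply the estimate in $t$, average over $\gamma$, and use invariance of the measure.

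(b) This is Weyl's integration formula. The locus $D=0$ is null by (a). Suppose first that $\ell\ne p$. The $\mathrm{Sp}_{2g}(\mathbb Q_\ell)$-conjugacy classes of similitudes $\gamma$ above $b$ correspond to the isometry classes of spaces $(K_\ell,\psi)$. The centralizer of $\gamma$ is $U$.

Write the eigenvalues as $t_i,q/t_i$, so that $\beta_i=t_i+q/t_i$. The conjugation map $(\mathrm{Sp}_{2g}/U)\times\gamma U\to\gamma\,\mathrm{Sp}_{2g}$ has Jacobian $\prod_\alpha(1-\alpha(\gamma))=\pm D/q^d$, where $\alpha$ runs over the roots. Relative to $\omega$, the map from $\gamma U$ to $b$ has Jacobian
$$\pm\prod_{i<j}(\beta_i-\beta_j)\prod_i(t_i-q/t_i)=\pm D^{1/2}.$$
So each class contributes to the density $|D|_\ell^{1/2}$ times the orbital integral of $\mathbf 1_{G_\ell}$. The group $\mathrm{Sp}_{2g}(\mathbb Q_\ell)$ is transitive on self-dual lattices. The orbital integral is therefore the sum of $1/\operatorname{vol}(\text{stabilizer})$ over the $U(\mathbb Q_\ell)$-orbits of $\gamma$-stable self-dual lattices. Summing over the classes gives $m_\ell(b)$.

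For $\ell=p$, the ring $R$ splits into two factors exchanged by the involution, and $\varpi$ is a unit in exactly one. Symplectic modules have the form $M_0\oplus M_0^\vee$, where $M_0\subset\mathbb Q_p^g$ is a $\gamma$-stable lattice. The torus $U$ is the centralizer of $\gamma$ in $\mathrm{GL}_g$. The same calculation applies, since $|\prod_{i\ne j}(1-t_i/t_j)|_p=|D|_p$.

(c) Let $b'\equiv b\pmod{\ell^{3j+1}}$. Then $v_\ell(D(b'))=j$, and we may assume both are admissible. The element $h_b'(\beta)$ divides $\ell^j$ in $O$. Newton's lemma gives a root $\beta'\in O$ of $h_{b'}$ with $\beta'\equiv\beta\pmod{\ell^{2j+1}}$. Likewise $2\varpi-\beta$ divides $\ell^j$ in $R$, so $T^2-\beta'T+q$ has a root $\varpi'\equiv\varpi\pmod{\ell^{j+1}}$.

By Nakayama's lemma, $O=\mathbb Z_\ell[\beta']$ and $R=O[\varpi']$. Thus $b$ and $b'$ give isomorphic pairs $O\subset R$. The involution is $x\mapsto\mathrm{Tr}_{R/O}(x)-x$, so this pair determines $m_\ell$.

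(d) We may assume $b$ is admissible. We compute the contribution of the modules $M\cong R$. The trace dual of $R$ is generated by $\theta=(h_b'(\beta)(\varpi-\bar\varpi))^{-1}$, and $\bar\theta=-\theta$. The possible forms are therefore $\mathrm{Tr}(a\theta x\bar y)$ with $a\in O^\times$. They give $[O^\times:\mathrm{Nm}\,R^\times]$ isomorphism classes, each with automorphism group $R^1=R^\times\cap U$.

Our measures are compatible with the norm sequence of tori, so $\operatorname{vol}R^\times=\operatorname{vol}R^1\cdot\operatorname{vol}\mathrm{Nm}\,R^\times$. The contribution to $m_\ell$ is thus
$$\frac{\operatorname{vol}O^\times}{\operatorname{vol}R^\times}=\Big|\frac{\operatorname{disc}O}{\operatorname{disc}R}\Big|_\ell^{1/2}\,\frac{\ell^{-g}|(O/\ell)^\times|}{\ell^{-2g}|(R/\ell)^\times|}=|D|_\ell^{-1/2}\rho_\ell(b).$$
Here we used $\operatorname{disc}R=(\operatorname{disc}h_b)^2J(b)$. If $\ell\nmid D$, then $R$ is the maximal order and every $M$ is free.

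(e) For $x\in\mathbb F_\ell$, let $1+\chi(x)$ count the distinct roots of $T^2-xT+q$ in $\mathbb F_\ell$. Unless $\ell=p\mid b_g$,
$$\rho_\ell(b)=1+\frac1\ell\sum_{x\in\mathbb F_\ell,\ h_b(x)=0}\chi(x)+O(\ell^{-2}).$$
For $\ell\ne p$ we have $\sum_x\chi(x)=-1$, so $\kappa_\ell=1+O(\ell^{-2})$. For $\ell=p$ we have $\chi(x)=1$ for $x\ne0$, so $\kappa_p=(1-1/p)+1/p+O(p^{-2})$. The bound $\kappa_\ell\le1$ follows from (b) and (d). The lower bound holds because the nonzero values of $\rho_\ell$ are at least $(2/3)^g$. ∎

We now separate the regular and singular parts of $\nu_\ell$. Put $\lambda_\ell=\rho_\ell/\kappa_\ell=1+r_\ell$. Then $\mathbb Er_\ell=0$ and $r_\ell\ll1/\ell$, except that $r_p=-1$ when $p\mid b_g$. Define
$$s_{\ell,0}=\kappa_\ell,\qquad s_{\ell,j}=\frac{\nu_\ell-\rho_\ell}{\lambda_\ell}\,\mathbf 1_{v_\ell(D)=j}\quad(j\ge1),$$
where $0/0=0$. Wherever $D\ne0$, we have $\nu_\ell=\lambda_\ell\sum_{j\ge0}s_{\ell,j}$.

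A *configuration* is a positive integer $m=\prod\ell^{j_\ell}$. Attach to it
$$s_m=\prod_\ell s_{\ell,j_\ell},\qquad w_m=\prod_\ell\mathbb E(\lambda_\ell s_{\ell,j_\ell}).$$

**Lemma 3.2.** The function $s_m$ has period $m^4$, and $0\le s_m\le m^{5g}$. Moreover,
$$\sum_mw_m=1,\qquad\sum_{m>y}w_m\ll y^{-c}.$$

*Proof.* For $j\ge1$, the function $\lambda_\ell s_{\ell,j}$ is nonnegative, has period $\ell^{4j}$, and has mean at most 1. Hence $s_{\ell,j}\le(3/2)^g\ell^{4gj}\le\ell^{5gj}$.

The means $\mathbb E(\lambda_\ell s_{\ell,j})$, for $j\ge0$, sum to 1 by Lemma 3.1(b). For $j\ge1$, parts (a) and (e) bound them by
$$O(\min(\ell^{-2},\ell^{-cj}))=O(\ell^{-3/2-cj/4}).$$
Taking Euler products gives $\sum w_m=1$ and $\sum w_mm^{c/8}\ll1$. ∎

## 4. The product formula

Call $b\in\mathcal R\cap\mathbb Z^g$ *generic* if $p\nmid b_g$, $h_b$ is irreducible, and $J(b)$ is not a square. Then $K=\mathbb Q(\varpi)$ is a CM quadratic extension of $F=\mathbb Q(\beta)$. Let $\chi_b$ be its quadratic character, and let $L_\ell$ be the product of the Euler factors of $L(1,\chi_b)$ above $\ell$. For $\ell\nmid D(b)$ we have $\nu_\ell(b)=\rho_\ell(b)=L_\ell$.

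The next formula is a version of those in [Ge, AAGG, MY]. We include a proof because we need all prime powers $q$.

**Proposition 4.1.** For generic $b$,
$$P(b)=\big(1+O(q^{-1/2})\big)\,\nu_\infty(b)\prod_\ell\nu_\ell(b),$$
with the primes taken in increasing order.

*Proof.* The rational forms in (I1) are $\psi_a(x,y)=\mathrm{Tr}(a\iota x\bar y)$, with $a\in F^\times$ totally positive and taken modulo norms from $K$. By class field theory, these classes correspond bijectively to the collections
$$(a_\ell)\in\bigoplus_\ell F_\ell^\times/\mathrm{Nm}\,K_\ell^\times\quad\text{with}\quad\prod_\ell\chi_{b,\ell}(a_\ell)=1.\tag{4.1}$$
Let $m_\ell(b;a_\ell)$ be the part of $m_\ell(b)$ coming from the class $a_\ell$.

The global norm-one torus $U$ has Tamagawa number 2, and $\operatorname{vol}U(\mathbb R)=(2\pi)^g$. So $U(\mathbb Q)\backslash U(\mathbb A_f)$ has volume $2(2\pi)^{-g}L(1,\chi_b)$ for the measure $\prod L_\ell|\omega|_\ell$. Group the self-dual lattices for $\psi_a$ into $U(\mathbb A_f)$-orbits. The mass $\sum1/|\mathrm{Aut}|$ of an orbit is this volume divided by the volume of a stabilizer. The class $a$ therefore has total mass
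$$2(2\pi)^{-g}L(1,\chi_b)\prod_\ell\frac{m_\ell(b;a_\ell)}{L_\ell}=2(2\pi)^{-g}\prod_\ell m_\ell(b;a_\ell).$$
Only finitely many collections contribute, since there is just one symplectic module when $\ell\nmid D(b)$.

The quadratic field $\mathbb Q(\sqrt{J(b)})$ ramifies at some prime $\ell$. For some $u\in\mathbb Z_\ell^\times$ we then have $\chi_{b,\ell}(u)=(u,J(b))_\ell=-1$. Replacing $a_\ell$ by $ua_\ell$ preserves $m_\ell(b;a_\ell)$ and changes the sign in (4.1). So the collections satisfying (4.1) contribute exactly half of the unrestricted sum.

The mass of the ppav's with $f_A=f_b$ is therefore
$$(2\pi)^{-g}\prod_\ell m_\ell(b)=(2\pi)^{-g}|D(b)|^{1/2}\prod_\ell\nu_\ell(b).$$
Divide by (2.3). ∎

## 5. Approximation by functions of small period

As in [DKS, MY], we truncate the Euler product using a zero density estimate. Call a generic $b$ *good* if $L(s,\chi_b)\ne0$ for $\Re s>1-\eta$ and $|\Im s|\le q$. Here $\eta=\eta(g)>0$ is a sufficiently small constant.

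**Lemma 5.1.** All but $O(q^{d/2-c})$ of the $b\in\mathcal R\cap\mathbb Z^g$ with $p\nmid b_g$ are good.

*Proof.* Factors of $h_b$ have roots of size $O(\sqrt q)$. So the number of $h_b$ with a factor of degree $k$ is $O(q^{d/2-k(g-k)/2})$.

Next, $J(b)=h_b(2\sqrt q)h_b(-2\sqrt q)=(b_g+u)^2-4qv^2$. Here $u$ and $v=b_{g-1}+4qb_{g-3}+\cdots$ are integers independent of $b_g$. We have $v=0$ for $O(q^{d/2-1/2})$ vectors $b$. If $v\ne0$, a square value of $J(b)$ gives a factorization of $4qv^2$, which leaves $q^{o(1)}$ choices of $b_g$.

It remains to count generic $b$ that are not good. Group them into classes under integer translation of the variable in $h_b$. Normalizing $0\le b_1<g$ shows that there are $O(q^{d/2-1/2})$ classes.

Fix one generic member of a class, with root $\beta$, and let $F=\mathbb Q(\beta)$. The other members correspond to the extensions $F(\sqrt{(\beta+n)^2-4q})$ with $|n|\le4\sqrt q$. Their characters have analytic conductor at most $q^C$. By (I2), if $\eta$ is small, only $O(q^{1/8})$ distinct such characters have a forbidden zero.

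We bound how often one character can occur. Put $G(n)=\prod_i((\beta_i+n)^2-4q)$. This polynomial is separable, since the $\beta_i$ are distinct and $|\beta_i|<2\sqrt q$. If $n$ and $n_0$ give the same character, taking norms shows that $G(n)G(n_0)$ is a square.

Fix $n_0$. By Weil's bound, for all but $O(\log q)$ primes $\ell$, the value $G(n)G(n_0)$ is a quadratic nonresidue for at least $\ell/3$ classes $n\bmod\ell$. The large sieve with $\ell\le q^{1/4}$ leaves $O(q^{1/4}\log q)$ values of $n$. So each class has $O(q^{3/8}\log q)$ members that are not good. ∎

Put $z=\exp(\sqrt{\log q})$. Let $2\le y\le\exp((\log q)^{1/3})$ and $Q=y^{15g+6}$. Put $r_n=\prod_{\ell\mid n}r_\ell$ for squarefree $n$, and $r_n=0$ otherwise. Define
$$V_x=\prod_{\ell\le x}\lambda_\ell,\qquad V=\sum_{n\le Q}r_n,\qquad S=\sum_{m\le y}s_m,\qquad W=VS.$$
By Lemma 3.2, $0\le S\le y^{5g+1}$. Also $W$ is a sum of at most $y^C$ functions, each of size at most $y^C$. Each has a period at most $y^C$ with no prime factor exceeding $Q$.

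**Theorem 5.2.** Uniformly in these parameters,
$$\mathbb E\Big|\prod_{\ell\le x}\nu_\ell-W\Big|\ll y^{-c}\qquad(x\ge Q),\tag{5.1}$$
$$\sum_{b\in\mathbb Z^g}|P(b)-\nu_\infty(b)W(b)|\ll y^{-c}.\tag{5.2}$$

*Proof.* The $r_n$ are orthogonal, and $\mathbb Er_n^2\ll_\varepsilon\gcd(n,p)\,n^{-2+\varepsilon}$. Treating the multiples of $p$ separately gives
$$\sum_{n>Q}\mathbb Er_n^2\ll Q^{-2/3}+p^{-1+\varepsilon}(Q/p)^{-2/3}\ll Q^{-2/3}.\tag{5.3}$$
Hence $\mathbb E|V_xS-W|\ll y^{5g+1}Q^{-1/3}=1/y$. Almost everywhere, $\prod_{\ell\le x}\nu_\ell\ge V_xS$. The two sides have means $1$ and $\sum_{m\le y}w_m$. Lemma 3.2 now gives (5.1).

*A lower bound for $P$.* Let $b$ be good. The Borel–Carathéodory inequality gives $\log L(s,\chi_b)\ll\log q$ for $\Re s\ge1-\eta/2$ and $|\Im s|\le q/2$. Perron's formula for $\log L(1+s,\chi_b)$, with the contour moved to $\Re s=-\eta/2$, then gives
$$\prod_{\ell>z}L_\ell=1+O\big(z^{-\eta/2}(\log q)^2\big).$$
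We have $\lambda_\ell(b)=L_\ell(1+O(\ell^{-2}))$ for $\ell\nmid D(b)$. At the $O(\log q)$ other primes, $\lambda_\ell(b)=L_\ell(1+O(1/\ell))$. Thus $\prod_\ell\lambda_\ell(b)=V_z(b)(1+O(z^{-c}))$. Since every $s_m$ is nonnegative, Proposition 4.1 yields
$$P(b)\ge\big(1-O(z^{-c})\big)\nu_\infty(b)V_z(b)S(b).\tag{5.4}$$

If $p\le z$, then (5.4) also holds when $p\mid b_g$, because $V_z(b)=0$. If $p>z$, only $O(q^{d/2}/z)$ integer points of $\mathcal R$ have $p\mid b_g$. By Lemma 5.1, in both cases (5.4) holds outside a set of $\nu_\infty$-mass $O(1/z)$. Note also that $V_z\ll(\log z)^C$ everywhere.

*Replacing $V_z$ by $V$.* We have $V_z=\sum r_n$, summed over the $n$ with no prime factor above $z$. Over these $n$,
$$\sum\|r_n\|_\infty\,n^{1/\log z}\ll(\log z)^C.$$
So the terms with $n>q^{1/10}$ contribute $O(z^{-1/10}(\log z)^C)$ pointwise. For the terms with $Q<n\le q^{1/10}$, expand the square and apply (2.1) and (5.3). The $\nu_\infty$-weighted mean square of their sum is
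$$\ll Q^{-2/3}+q^{1/10-1/4}(\log z)^C.$$
It follows that $\sum_b\nu_\infty|V_z-V|S\ll1/y$.

*Conclusion.* We have shown that $P\ge\nu_\infty W-\mathcal E$ for some $\mathcal E\ge0$ with $\sum_b\mathcal E(b)\ll1/y$. Since $\sum_b P(b)=1$,
$$\sum_b|P-\nu_\infty W|\le1-\sum_b\nu_\infty W+2\sum_b\mathcal E.$$
By (2.1) and (5.1), $\sum_b\nu_\infty W=1+O(y^{-c})$. This proves (5.2). ∎

## 6. Summing over primes

**Lemma 6.1.** Fix $B_1,B_2>0$. For $m\le(\log q)^{B_1}$ and $a\in\mathbb Z^g$,
$$\sum_{\substack{b\equiv a\ (m)\\N(b)\text{ prime}}}\nu_\infty(b)=\frac{\Lambda_m(N(a))}{m^g\,g\log q}+O\big((\log q)^{-B_2}\big).$$

*Proof.* Enclose $\mathcal R$ in a box $|b_i|\le Cq^{i/2}$. On this box, the affine function
$$N(b)=(q+1)^g+\sum_ib_i(q+1)^{g-i}$$
takes values in an interval $I=(X,X+H]$ with $X\sim q^g$ and $H\asymp q^{g-1/2}$. Since $g\ge2$, we have $H\gg X^{3/4}$, so (I3) applies. Put $\varphi=(g\log q)\mathbf 1_{\rm primes}-\Lambda^\sharp$ on $I$. Prime powers and the variation of $\log n$ on $I$ are negligible, so $\|\widehat\varphi\|_\infty\ll_BH(\log q)^{-B}$ for every $B$.

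Let $\mathcal B$ be any sub-box, and put $F_i(\alpha)=\min(q^{i/2},\|\alpha\|^{-1})$. Apply Fourier inversion, sum the geometric series in each $b_i$, and substitute $\alpha$ for $m\alpha$. This gives
$$\sum_{b\in\mathcal B,\ b\equiv a\ (m)}\varphi(N(b))\ll\|\widehat\varphi\|_\infty\,\mathcal I_g,\qquad\mathcal I_k=\int_0^1\prod_{i=1}^kF_i\big((q+1)^{k-i}\alpha\big)\,d\alpha.$$
For $k\ge2$ and every $\theta$,
$$\frac1{q+1}\sum_{j=0}^qF_k\Big(\frac{\theta+j}{q+1}\Big)\ll q^{k/2-1}+\log q\ll q^{k/2-1}\log q.$$
Hence $\mathcal I_k\ll q^{k/2-1}(\log q)\,\mathcal I_{k-1}$. Since $\mathcal I_1\ll\log q$, we get $\mathcal I_g\ll q^{d/2}H^{-1}(\log q)^g$. The sum over $\mathcal B$ is therefore $O_B(q^{d/2}(\log q)^{-B})$ for every $B$.

Now cut each side of the large box into $L$ equal parts, where $L$ is about a large fixed power of $\log q$. On each sub-box, $\nu_\infty$ is constant up to $O(q^{-d/2}L^{-1/2})$. For fixed $b_1,\dots,b_{g-1}$, the values $N(b)$ run through at least $\sqrt q$ consecutive members of the class $N(a)\bmod m$. By the fundamental lemma of the sieve, the mean of $\Lambda^\sharp$ on them is $\Lambda_m(N(a))(1+O(1/z))$. Summing over the sub-boxes and using (2.1) finishes the proof. ∎

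**Proof of Theorem 1 for ppav's.** By Lemma 3.1, $\mathbb E|\nu_\ell-\rho_\ell|\ll\ell^{-2}$. Also $\rho_\ell=1+O(1/\ell)$ unless $\ell=p\mid b_g$. The conditions $p\mid b_g$ and $p\mid N(b)$ are independent, since $g\ge2$. Hence
$$\delta_\ell=1-1/\ell+O(\ell^{-2}).\tag{6.1}$$
Some class $b\bmod\ell$ has $\ell\nmid b_gN(b)$, so $\delta_\ell\ge(2/3)^g\ell^{-g}$. Together these bounds give $\mathfrak S_g(q)\asymp1$.

Take $y$ to be a large fixed power of $\log q$, and let $\Pi=\prod_{\ell\le Q}\ell$. Apply (5.2), and then apply Lemma 6.1 to each periodic term of $W$. Since $N$ is equidistributed modulo every prime, the Chinese remainder theorem lets us replace each $\Lambda_m$ by $\Lambda_\Pi$ in the resulting means. Thus
$$\sum_{N(b)\text{ prime}}P(b)=\frac{\mathbb E\big(W\Lambda_\Pi(N)\big)}{g\log q}+O(y^{-c}).$$
As $\Lambda_\Pi\ll\log Q$, (5.1) and (6.1) give
$$\mathbb E\big(W\Lambda_\Pi(N)\big)=\prod_{\ell\le Q}\frac{\delta_\ell}{1-1/\ell}+O(y^{-c}\log Q)=\mathfrak S_g(q)+O(y^{-c}\log Q).$$
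Taking the exponent of $y$ large in terms of $B$ proves the formula. ∎

**Remark 6.2.** The proof allows any additional condition on $b\bmod2$: multiply each term of $W$ by its indicator. The only change is that $\delta_2$ becomes the $\mu_2$-probability that $N$ is odd and the condition holds.

**Proof of Theorem 1 in genus 2.** A genus 2 curve $C$ has exactly $q^4|\mathrm{GL}_2(\mathbb F_q)|/|\mathrm{Aut}\,C|$ smooth models $y^2+hy=f$, with $h$ and $f$ binary forms of degrees 3 and 6. So the total mass of the curves is $q^3(1+O(1/q))$. By Torelli's theorem [Se], $C\mapsto\mathrm{Jac}\,C$ is injective on $\mathbb F_q$-isomorphism classes and preserves automorphism groups. By (2.3), a random Jacobian and a random ppav differ by $O(q^{-1/2})$ in total variation. ∎

## 7. Genus 3

We prove Theorem 3, which also completes the proof of Theorem 1.

### The sign

Take $g=3$ and $n\in\{3,4\}$ prime to $p$. Fix $E$ as in §2 and write $X=X_E$. Let $Z$ be the fine moduli space of smooth genus 3 curves with a symplectic isomorphism $\alpha:E\cong(\mathrm{Jac}\,C)[n]$. It is smooth and geometrically irreducible of dimension 6 [DM].

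We recall the standard properties of the Torelli map $\tau:Z\to X$ [OS, Se]. Its nonempty geometric fibres are $\{(C,\pm\alpha)\}$, and these two points are distinct exactly when $C$ is not hyperelliptic. Its cotangent map is $\mathrm{Sym}^2H^0(\omega_C)\to H^0(\omega_C^2)$, which is an isomorphism exactly when $C$ is not hyperelliptic. So the non-hyperelliptic locus $Z^0$ is an étale double cover of a dense open set $X^0\subset X$.

Geometrically, these varieties and the graph of $\tau$ come from fixed schemes over $\mathbb Z[1/n,\zeta_n]$. They therefore have bounded complexity.

For $x\in X^0(\mathbb F_q)$, let $1+\epsilon(x)$ be the number of rational points of $Z$ above $x$. Put $\epsilon=0$ off $X^0$. Formula (2.2) holds equally for curves, with $Z$ in place of $X$. The complements of $X^0$ and $Z^0$ have $O(q^5)$ points. Theorem 3 therefore follows from the next proposition.

**Proposition 7.1.** If $|\varphi|\le1$ and $\varphi(x)$ depends only on $f_{A_x}$, then
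$$\sum_{x\in X(\mathbb F_q)}\epsilon(x)\varphi(x)\ll q^{6-\delta}.$$

### Hecke correspondences

Let $\mathcal P$ be the set of primes $\ell\le w$ with $\ell\equiv1\pmod n$ and $\ell\ne p$. We choose $w$ at the end. For $\ell\in\mathcal P$, let $Y_\ell$ classify pairs $(x,L)$ with $L\subset A_x[\ell]$ Lagrangian. It is finite étale over $X$, of degree $O(\ell^6)$.

The quotient $A_x/L$ has a principal polarization. Since $\ell\equiv1\pmod n$, it inherits a symplectic level structure, and so defines a point $x/L\in X$. The map
$$(x,L)\longmapsto(x/L,\ A_x[\ell]/L)\tag{7.1}$$
is an involution of $Y_\ell$.

Put $Y_{\ell,\ell'}=Y_\ell\times_XY_{\ell'}$. It has three finite étale maps $\pi_0,\pi_1,\pi_2$ to $X$, sending $(x,L,L')$ to $x$, $x/L$ and $x/L'$. The geometric monodromy at level prime to $pn$ is the full symplectic group [FC]. Thus $Y_{\ell,\ell'}$ is geometrically irreducible for $\ell\ne\ell'$. For $\ell=\ell'$ it has four geometric components, indexed by $\dim L\cap L'$. Each is defined over $\mathbb F_q$, and one is $Y_\ell$.

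**Lemma 7.2.** If $\ell\ne\ell'$, the pullbacks of $Z^0\to X^0$ by $\pi_1$ and $\pi_2$ define distinct nontrivial quadratic extensions of the geometric function field of $Y_{\ell,\ell'}$.

*Proof.* Work over $\overline{\mathbb F}_q$. Let $\Sigma\subsetneq X$ be the branch locus of the normalization of $X$ in the function field of $Z$. By Zariski's main theorem, $Z$ is open in this normalization. Hence $\Sigma$ contains all hyperelliptic Jacobians. In particular it contains an ordinary point, by [GP] for odd $p$ and by the Deuring–Shafarevich formula for $p=2$.

Normalization commutes with étale base change. So the two pullbacks have the nonempty branch loci $\pi_1^{-1}\Sigma$ and $\pi_2^{-1}\Sigma$. It suffices to show that these differ.

Suppose they are equal. For $\Omega\subset X$, let $T_\ell\Omega$ be the set of all $x/L$ with $x\in\Omega$. By (7.1), our assumption gives $T_{\ell'}T_\ell\Sigma\subset\Sigma$. The operations $T_\ell$ and $T_{\ell'}$ commute, and $\Omega\subset T_{\ell'}^2\Omega$. Hence
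$$T_\ell^2\Sigma\subset(T_{\ell'}T_\ell)^2\Sigma\subset\Sigma.$$
So $\Sigma\cup T_\ell\Sigma$ is a closed $T_\ell$-stable set of dimension at most 5.

By the Cartan decomposition, $\mathrm{GSp}_6(\mathbb Q_\ell)$ is generated by $\mathrm{GSp}_6(\mathbb Z_\ell)$ and $\mathrm{diag}(\ell I_3,I_3)$. The image of our set in $\mathcal A_3$ therefore contains the whole $\ell$-power Hecke orbit of an ordinary point. This contradicts (I4). ∎

**Lemma 7.3.** For $\ell,\ell'\in\mathcal P$, each component $Y$ of $Y_{\ell,\ell'}$ has $q^6+O(w^Cq^{11/2})$ rational points. If $\ell\ne\ell'$, then
$$\sum_{v\in Y(\mathbb F_q)}\epsilon(\pi_1v)\,\epsilon(\pi_2v)\ll w^Cq^{11/2}.$$

*Proof.* Let $Y'\subset X^3$ be the image of the finite map $(\pi_0,\pi_1,\pi_2)$.

*The map $Y\to Y'$ is birational.* By full monodromy, the geometric generic ppav has endomorphism ring $\mathbb Z$. Two isogenies from it with the same target and degree thus differ by a sign. So generically $x$ and $x/L$ determine $L$. Since $\pi_0$ is étale, birationality follows. A finite birational map is an isomorphism over the smooth locus of its target. All fibres have size at most $\deg\pi_0\ll w^{12}$.

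*Degree bound.* Work geometrically. The minimal compactification [FC, V.2.5] embeds $X$ in a fixed projective space by a fixed power of the Hodge line bundle. The closure $X^*$ has bounded degree, and its boundary has codimension at least 3. Let $Y^*$ be the normalization of $X^*$ in $Y$ via $\pi_0$, and let $\mathcal L=\pi_0^*\mathcal O(1)$. This bundle is ample and globally generated.

Isogenies of degree prime to $p$ identify Hodge bundles, so $\pi_i^*\mathcal O(1)\cong\mathcal L$ on $Y$. The Segre coordinates of $Y\to X^3$ are thus sections of $\mathcal L^{\otimes3}$. They extend to $Y^*$, because $Y^*$ is normal and $Y^*\setminus Y$ has codimension at least 3. By Bézout's inequality, six sections of $\mathcal L^{\otimes3}$ have at most $3^6\deg\pi_0\deg X^*$ isolated common zeros. So the closure of $Y'$ has degree $O(w^{12})$.

A projective variety of degree $\Delta$ is cut out by forms of degree at most $\Delta$, and scheme-theoretically so at its smooth points [Mu]. By the Jacobian criterion, the smooth and singular loci of $Y'$ have complexity $O(w^C)$.

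*Counting.* Let $Y''$ be the intersection of the smooth locus of $Y'$ with $X\times X^0\times X^0$. It identifies with a dense open subset of $Y$. By (I5), it has $q^6+O(w^Cq^{11/2})$ rational points, and its complement in $Y$ has $O(w^Cq^5)$. This proves the first claim.

Let $\ell\ne\ell'$. Pull back $Z^0\to X^0$ to $Y''$ along $\pi_1$, along $\pi_2$, and along both. These three covers are locally closed in $X^3\times Z$ or $X^3\times Z^2$, with complexity $O(w^C)$. They are geometrically irreducible by Lemma 7.2. Write $\epsilon_i=\epsilon\circ\pi_i$. By (I5), each of
$$1,\qquad1+\epsilon_1,\qquad1+\epsilon_2,\qquad(1+\epsilon_1)(1+\epsilon_2)$$
has sum $q^6+O(w^Cq^{11/2})$ over $Y''(\mathbb F_q)$. The second claim follows by subtraction. ∎

**Proof of Proposition 7.1.** For $x\in X(\mathbb F_q)$ put
$$k(x)=\sum_{\ell\in\mathcal P}\sum_L1,\qquad t(x)=\sum_{\ell\in\mathcal P}\sum_L\epsilon(x/L),$$
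where $L$ runs over the $\mathbb F_q$-rational Lagrangians in $A_x[\ell]$. Isogenous varieties have the same characteristic polynomial, so $\varphi(x/L)=\varphi(x)$. The involution (7.1) then gives $\sum_x\varphi t=\sum_x\varphi\epsilon k$. Therefore
$$|\mathcal P|\sum_x\varphi\epsilon=\sum_x\varphi t-\sum_x\varphi\epsilon\,(k-|\mathcal P|).$$
Expanding the squares and applying Lemma 7.3 gives
$$\sum_xt(x)^2+\sum_x(k(x)-|\mathcal P|)^2\ll|\mathcal P|q^6+w^Cq^{11/2},$$
where the first term comes from $\ell=\ell'$. Choose $w=q^{1/(2C)}$. By Cauchy–Schwarz, $\sum_x\varphi\epsilon\ll q^6|\mathcal P|^{-1/2}$. Since $|\mathcal P|\gg w/\log w$, the proposition follows. ∎

## 8. Proofs of the corollaries

**Proof of Corollary 2.** The models of a random curve in Conjectures 2, 5 and 7 differ from ours by $O(1/q)$ in total variation. This follows from the count of equations at the end of §6, after completing the square when $q$ is odd. The Hasse–Weil interval has length $\asymp q^{3/2}$ and lies near $q^2$. By Huxley's theorem, its density of primes is asymptotic to $1/(2\log q)$. Substituting the values of $\delta_\ell$ shows that the constants in Conjectures 2 and 7 equal $\mathfrak S_2(q)$. Both conjectures now follow from Theorem 1.

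Choosing a monic quintic weights each curve by its number of rational Weierstrass points, up to a common factor $1+O(1/p)$. Frobenius permutes the six Weierstrass points through $S_6\cong\mathrm{Sp}_4(\mathbb F_2)$. The Jacobian has odd order exactly when no pair of these points is stable. The cycle type is then $(6)$, $(3,3)$ or $(5,1)$, and these classes have 120, 40 and 144 elements.

Only the last type has a fixed point, and it has exactly one. It is characterized by $f_A\equiv T^4+T^3+T^2+T+1\pmod2$. Remark 6.2 gives Conjecture 3, since $144/304=9/19$.

For Conjecture 5, fix $w$. By (2.2) and the count of $X_E(\mathbb F_p)$, Frobenius equidistributes modulo $\prod_{\ell\le w}\ell$ as $p\to\infty$. This gives the factors with $\ell\le w$. Non-cyclicity at a prime $\ell>w$ requires $\ell^2\mid N(b)$, and hence $\ell\le2p$. By (5.2), counting in the variable $b_2$, the probability that this happens for some $\ell>w$ is
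$$\ll y^{-c}+y^C\sum_{w<\ell\le2p}\Big(\frac1{\ell^2}+\frac1p\Big)\ll y^{-c}+y^C\Big(\frac1w+\frac1{\log p}\Big).$$
Let $p$, then $w$, then $y$ tend to infinity. ∎

**Proof of Corollary 4.** (a) Let $\mathrm{ST}_3$ be the density of the trace on $\mathrm{USp}_6$, and let $\sigma_\ell$ be the density of the trace on $G_\ell$. Ma and Yap [MY, Theorem 1.7] prove, for three-dimensional ppav's over $\mathbb F_p$,
$$\sum_{t\in\mathbb Z}\Big|\Pr(\text{trace}=t)-p^{-1/2}\,\mathrm{ST}_3(t/\sqrt p)\prod_{\ell\ne p}\sigma_\ell(t)\Big|\ll_\varepsilon(\log p)^{-1+\varepsilon}.$$
By Theorem 3, the same bound holds for curves of genus 3. The conjecture asserts that this sum tends to zero. This is our only use of a result from the preprint [MY].

(b) By Honda–Tate theory, the ordinary isogeny classes correspond to the $b\in\mathcal R\cap\mathbb Z^3$ with $p\nmid b_3$. By Lemma 5.1 we may restrict to good $b$. We may assume $\delta\le1$ in Theorem 3. As a polynomial in $b_3$, $D(b)$ has degree 4 and leading coefficient $-27$. So only $O(q^{3-\delta/4})$ of these vectors have $|D(b)|\le q^{6-\delta}$.

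For the remaining good $b$, we have $S\ge s_1\gg1$ and $V_z\gg(\log q)^{-C}$. Hence (5.4) gives $P(b)\gg q^{-3-\delta/2}(\log q)^{-C}$. By Theorem 3, the classes containing no Jacobian have total probability $O(q^{-\delta})$. So at most $O(q^{3-\delta/2}(\log q)^C)$ of the remaining classes contain no Jacobian. ∎
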